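\documentclass[11pt]{article}
\usepackage{latexsym,amssymb,amsmath,amsfonts}

\newcommand{\NN}{\mathbb{N}} \newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}} \newcommand{\CC}{\mathbb{C}}
\newcommand{\SL}{\mathrm{SL}} \newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\gL}{\mathfrak{g}} \newcommand{\sL}{\mathfrak{sl}}
\newcommand{\prf}{{\sl Proof.\ }}
\newcommand{\qed}{\hfill$\Box$\medskip}

\newtheorem{satz}{\bf Theorem}
\newtheorem{df}{\sc Definition}[section]
\newtheorem{cor}[df]{\sc Corollary}
\newtheorem{thr}[df]{\bf Theorem}
\newtheorem{lem}[df]{\sc Lemma}
\newtheorem{prp}[df]{\sc Proposition}

\begin{document}

\title{\sc Undecidability of Freeness and Discreteness for Isometry Groups of
Higher Rank Symmetric Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For semigroups of integer matrices, freeness has been known to be undecidable
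since 1991. The corresponding question for groups has remained open, and the
usual source of unsolvable problems about matrix groups, the direct product of
two free groups, does not answer it. We prove that for $n\ge 8$ no algorithm
decides whether finitely many given matrices in $\SL_n(\ZZ)$ generate a free
group, even if this group is known to be Zariski dense. In dimension $120$ two
matrices suffice. The proof rests on a Schottky construction with parabolic
generators whose general position hypothesis encodes an unsolvable word problem.
The same construction shows that discreteness is undecidable for Zariski dense
subgroups of $\SL_n(\RR)$ with rational generators. A variant shows that
freeness is undecidable in a right-angled Artin group, and hence in braid groups
on sufficiently many strands.
\end{abstract}

\section{Introduction}

Let $G=\SL_n(\RR)$ act on the symmetric space $X=G/\mathrm{SO}(n)$, and let
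$\Gamma\subset G$ be the group generated by a finite list of matrices with
rational entries. The {\sf freeness problem} asks for an algorithm which reads
the list and decides whether $\Gamma$ is a free group. The {\sf discreteness
problem} asks for an algorithm which decides whether $\Gamma$ is discrete.

The purpose of this paper is to show that neither algorithm exists if $n\ge 8$.
By the theorem of J.~Tits (\cite{T}) free subgroups of $G$ are abundant, but it
is notoriously hard to tell whether a given subgroup is one of them. If the
generators satisfy a relation, a search will find it; the difficulty is to
certify that they satisfy none. For {\sl semigroups} of integer $3\times 3$
matrices, freeness is undecidable by a result of D.~Klarner, J.-C.~Birget and
W.~Satterfield (\cite{KBS}, see also \cite{CHK}). Their matrices are triangular,
so they generate solvable groups and give no information on our problem. The
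question for groups is raised for example in \cite{DF} and in the problem list
\cite{KDK}, and to our knowledge it has not been answered before.

Many other problems about subgroups of $\SL_n(\ZZ)$, $n\ge 4$, are known to be
unsolvable because $\SL_4(\ZZ)$ contains the square $F\times F$ of a nonabelian
free group. This goes back to K.~Mihailova (\cite{Mi}) for membership and to
C.~F.~Miller (\cite{M}) for isomorphism. Inside $F\times F$, however, freeness
is decidable: a subgroup is free precisely if one of the two projections is
injective on it, and this can be tested by computing a presentation of the
image. So we need groups which contain no copy of Mihailova's subgroup and
nevertheless depend on its membership problem.

Our starting point is the construction of Schottky groups with parabolic
generators in higher rank by G.~Link (\cite[section~3]{L}). There one takes
isometries whose fixed points at infinity lie in each other's visibility sets,
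passes to high powers, and applies Klein's criterion to small neighbourhoods of
the fixed points. We run this argument for two parabolic isometries and all
their conjugates under a fixed free group. The visibility hypothesis then
consists of infinitely many conditions. We arrange that each of them either
holds with a uniform margin or fails completely, that a single failure produces
a relation, and that a failure occurs if and only if a given word is trivial in
a group with unsolvable word problem. This leads to Theorems~\ref{Free},
\ref{Two} and \ref{Discrete}, which in short form read as follows.

\begin{satz}
For $n\ge 8$ there is no algorithm which decides whether $16$ given matrices in
$\SL_n(\ZZ)$ generate a free group. This remains true if the group is known to
be Zariski dense in $\SL_n$, and known either to be free on the given matrices
or to contain $\ZZ^2$.
\end{satz}
\begin{satz}
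There is no algorithm which decides whether two given matrices in
$\SL_{120}(\ZZ)$ generate a free group.
\end{satz}
If we allow a denominator in one of the generators, the same failure of
visibility destroys discreteness.
\begin{satz}
For $n\ge 8$ there is no algorithm which decides whether $16$ given matrices in
$\SL_n(\ZZ[1/2])$ generate a discrete subgroup of $\SL_n(\RR)$. This remains
true if the group is known to be either free and discrete, or dense.
\end{satz}
The construction also has a combinatorial counterpart, Theorem~\ref{Artin}.
\begin{satz}
Freeness of finitely generated subgroups is undecidable in a certain
right-angled Artin group with ten generators, and in all braid groups on
sufficiently many strands.
\end{satz}

Let us compare these statements with the closest earlier work. M.~Kapovich
(\cite{K}) proved that discreteness of two-generator subgroups of
$\mathrm{PSL}_2(\CC)$ is undecidable in the Blum--Shub--Smale model. That result
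concerns arbitrary complex input, whereas ours concerns Turing machines with
rational input. In the positive direction, M.~Kapovich, B.~Leeb and J.~Porti
(\cite{KLP}) gave a procedure which terminates exactly for Anosov
representations, and so certifies freeness and discreteness of many groups. By
Theorems~1 and~3, no procedure of this kind can cover all free discrete groups.
E.~Breuillard and G.~Kocharyan (\cite{BK}) showed that one cannot decide whether
a matrix coefficient vanishes somewhere on a finitely generated matrix group. We
also translate a word problem into the vanishing of a coefficient; what we need
in addition is that every nonzero value is comparable to the norm of the matrix.
Ping-pong with transvections is classical, see for instance \cite{Hu} and
\cite{GM}. Finally, freeness is decidable in the virtually free group
$\SL_2(\ZZ)$, and our method leaves the dimensions $3\le n\le 7$ open.

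The text is divided as follows. Section~2 collects what we need about parabolic
isometries, about one particular free subgroup of $\SL_2(\ZZ)$, and about fibre
products. In section~3 we introduce the two parabolic isometries, estimate their
dynamics, and construct the free groups in Theorem~\ref{freeconst}. In section~4
we determine what happens when visibility fails and deduce the undecidability
results.

\section{Preliminaries}

In this section we fix notation and prepare the ingredients of the construction.

\subsection{Transvections and visibility}\label{transv}

For a vector $v\in\RR^n$ and a linear form $f$ we write $v\cdot f$ for the
endomorphism $u\mapsto f(u)v$. If $v\neq 0$, $f\ne 0$ and $f(v)=0$, the maps
$$ T(t)=1+t\,v\cdot f\,,\qquad t\in\RR\,,$$
form a one-parameter subgroup of $G$. We call its nontrivial elements {\sf
transvections}, in the sense of linear algebra. They are unipotent, so they act
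on $X$ as strictly parabolic isometries.

The lines in $\RR^n$ form a $G$-orbit in the geometric boundary of $X$, and so
do the hyperplanes. A line $\RR u$ belongs to the visibility set of the
hyperplane $\ker f$, that is, the two can be joined by a geodesic, if and only
if $f(u)\neq 0$. In this case $T(t)\RR u$ converges to $\RR v$ as
$|t|\to\infty$. This picture explains our terminology; the proofs use only
linear algebra.

Throughout, $\Vert u\Vert$ denotes the maximum norm of a vector $u$.

\subsection{A free subgroup of $\SL_2(\ZZ)$}

We put
$$ U=\begin{pmatrix}1&11\\0&1\end{pmatrix},\qquad
B=\begin{pmatrix}1&0\\2&1\end{pmatrix},\qquad s_1=UBU^{-1},\qquad
s_2=U^{-1}BU\,,$$
and $F:=\langle s_1,s_2\rangle$. For $x\in F$ let $h(x)$ be the largest absolute
value of an entry of $x$. The group $F$ is chosen so that this maximum is always
attained at the same place.

\begin{lem}\label{corner}
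The group $F$ is free with basis $s_1,s_2$. If
$x=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in
F\setminus\{1\}$, then
$$ h(x)=|b|\ge 11\qquad\mbox{and}\qquad |a|,\,|c|,\,|d|\le |b|/10\,.$$
\end{lem}
\prf We let matrices act on $\RR\cup\{\infty\}$ by M\"obius transformations. If
$m$ is a nonzero integer and $|\xi|>1$, then $B^m\xi=1/(2m+1/\xi)$ has absolute
value less than one. Hence with $I_1=(10,12)$ and $I_2=(-12,-10)$, the element
$s_i^m$ maps the complement of $\overline{I_i}$ into $I_i$. Every nontrivial
reduced word in $s_1,s_2$ therefore sends $0$ into $I_1\cup I_2$, which proves
the first claim.

For $x\ne 1$ it follows that $x(0)=b/d$ and $x^{-1}(0)=-b/a$ lie in
$I_1\cup I_2$. So $a$ and $d$ are nonzero integers of absolute value less than
$|b|/10$, and $|b|\ge 11$. Finally $|bc|=|ad-1|\le 2|ad|<b^2/50$. \qed

\subsection{Fibre products}\label{fibre}

V.~Borisov (\cite{Bo}) constructed a finitely presented group with $12$ defining
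relations and unsolvable word problem. By the theorem of G.~Higman,
B.~H.~Neumann and H.~Neumann (\cite{HNN}), a countable group with $m$ defining
relations embeds in a group with two generators and $m$ defining relations. We
may therefore fix $r_1,\ldots,r_{12}\in F$ whose normal closure $R\subset F$ has
the following property:
\begin{equation}\label{word}
\mbox{no algorithm decides whether a given word in $s_1,s_2$ belongs to $R$.}
\end{equation}
In particular $R\neq\{1\}$. The value $12$ affects only the numbers $16$ and
$120$ in our theorems.

Following \cite{Mi}, we consider the fibre product
$M:=\{(y,z)\in F\times F\;|\,yR=zR\}$. It is generated by the $14$ pairs
$$ (s_1,s_1),\ (s_2,s_2),\ (1,r_1),\ \ldots,\ (1,r_{12})\,.$$
Indeed, the group they generate contains the diagonal, hence $\{1\}\times R$,
hence every $(y,z)=(y,y)(1,y^{-1}z)\in M$. We denote these pairs by
$(y_m,z_m)$, $1\le m\le 14$, and remove the relations between them by adding a
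coordinate:
$$ \alpha_m:=(s_1^ms_2s_1^{-m},\,y_m,\,z_m)\,,\qquad
A:=\langle\alpha_1,\ldots,\alpha_{14}\rangle\subset F^3\,.$$

\begin{lem}\label{groupA}
The group $A$ has the following properties.
\begin{enumerate}
\item[(a)] $A$ is free with basis $\alpha_1,\ldots,\alpha_{14}$, and an element
of $A$ is determined by its first coordinate.
\item[(b)] For $g\in F$, the coset $A\cdot(1,1,g)$ meets
$F\times\{1\}\times\{1\}$ if and only if $g\in R$.
\item[(c)] $A$ contains an element $\kappa=(x_0,1,1)$ with $x_0\ne 1$.
\item[(d)] $A$ is Zariski dense in $\SL_2(\CC)^3$.
\end{enumerate}
\end{lem}
\prf The elements $s_1^ms_2s_1^{-m}$ freely generate a subgroup of $F$, which
gives (a). The last two coordinates map $A$ onto $M$, and $(1,g^{-1})\in M$ if
and only if $g\in R$; this is (b). Since $M$ contains $R\times R$, it is not
free. So the kernel $K$ of $A\to M$ is nontrivial, and (c) follows.

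Being nontrivial normal subgroups of nonabelian free groups, $K$ and $R$ are
nonabelian free groups. As proper algebraic subgroups of $\SL_2(\CC)$ are
virtually solvable, $K$ is Zariski dense in the first factor of $\SL_2(\CC)^3$,
and $R\times R\subset M$ is Zariski dense in the product of the other two. This
proves (d). \qed

\section{Schottky groups with parabolic generators}

From now on $n\ge 8$ is fixed. In this section we let $F^3$ act on $\RR^n$,
choose two one-parameter groups of transvections, and study how their conjugates
are placed with respect to each other.

\subsection{Two parabolic isometries}

We write $\RR^n=V\oplus V'$ with $V=\RR^2\otimes\RR^2\otimes\RR^2$ and
$V'=\RR^{n-8}$, each with its standard basis. The summand $V'$ serves only to
obtain Zariski density for $n>8$; if $n=8$, all terms involving it are to be
omitted. Let $e'$ be the first basis vector of $V'$ and $f'$ the corresponding
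coordinate on $\RR^n$. We choose $\zeta\in\SL_{n-8}(\ZZ)$ which permutes the
basis of $V'$ cyclically up to sign, and define a homomorphism
$\psi:F\to\langle\zeta\rangle$ by $\psi(s_1)=1$, $\psi(s_2)=\zeta$. For
$w=(x,y,z)\in F^3$ we put
$$ \pi(w):=(x\otimes y\otimes z)\oplus\psi(x)\in\SL_n(\ZZ)\,,\qquad
h(w):=h(x)h(y)h(z)\,.$$
Then $h(w)$ is the largest absolute value of an entry of $\pi(w)$. Each row of
$\pi(w)$ has at most eight nonzero entries, so
\begin{equation}\label{upper}
\Vert\pi(w)u\Vert\le 8\,h(w)\,\Vert u\Vert\qquad\forall\,u\in\RR^n\,.
\end{equation}

Let $e_1,e_2$ be the basis of $\RR^2$, and write $u=u_1e_1+u_2e_2$ for
$u\in\RR^2$. We define vectors and linear forms on $\RR^2$ by
$$ p_1=e_2\,,\qquad p_2=e_1+e_2\,,\qquad \varphi_1(u)=u_1\,,\qquad
\varphi_2(u)=u_1-u_2\,,$$
and on $\RR^2\otimes\RR^2$ by
\begin{align*}
q_1&=e_1\otimes e_1+e_2\otimes e_2\,, &
\chi_1(u\otimes u')&=u_1u_1'+u_1u_2'+u_2u_1'\,,\\
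q_2&=e_2\otimes e_2\,, & \chi_2(u\otimes u')&=(u_1+u_2)(u_1'+u_2')\,.
\end{align*}
Extending linear forms on $V$ by zero on $V'$, we finally put
\begin{align*}
v_1&:=p_1\otimes q_1+e'\,, & f_1&:=\varphi_1\otimes\chi_1\,,\\
v_2&:=p_2\otimes q_2\,, & f_2&:=\varphi_2\otimes\chi_2+f'\,.
\end{align*}
Notice that $\Vert v_i\Vert=1$ and $|f_i(u)|\le 9\Vert u\Vert$ for all
$u\in\RR^n$. From $\varphi_i(p_i)=0$ we get $f_i(v_i)=0$, so we have two
one-parameter groups of transvections
$$ T_i(t):=1+t\,v_i\cdot f_i\,,\qquad i=1,2\,.$$

\subsection{Uniform visibility}

Whether the line through $\pi(w)v_j$ is visible from $\ker f_i$ is measured by
the coefficient
$$ C_{ij}(w):=f_i\big(\pi(w)v_j\big)\,,\qquad i,j\in\{1,2\},\ w\in F^3\,.$$

\begin{df}
Let $w=(x,y,z)\in F^3$. The triple $(i,w,j)$ is called {\sf degenerate} if
either $i=j$ and $x=1$, or $(i,j)=(1,2)$ and $y=z=1$. Otherwise it is called
{\sf transversal}.
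\end{df}

The next proposition is the heart of the construction. It says that each
coefficient is either zero or, up to a constant factor, as large as
(\ref{upper}) allows.

\begin{prp}\label{gap}
If $(i,w,j)$ is degenerate, then $C_{ij}(w)=0$. If $(i,w,j)$ is transversal,
then $|C_{ij}(w)|\ge h(w)/3$.
\end{prp}
\prf We put $P_{ij}(x):=\varphi_i(xp_j)$ and
$Q_{ij}(y,z):=\chi_i\big((y\otimes z)q_j\big)$. Then
\begin{equation}\label{factor}
C_{ij}(w)=P_{ij}(x)\,Q_{ij}(y,z)\qquad\mbox{for}\quad (i,j)\neq(2,1)\,,
\end{equation}
while $C_{21}(w)$ differs from $P_{21}(x)Q_{21}(y,z)$ by
$f'(\psi(x)e')\in\{-1,0,1\}$.

For $x=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ we have
\begin{equation}\label{Pij}
P_{11}=b\,,\quad P_{12}=b+a\,,\quad P_{21}=b-d\,,\quad P_{22}=b+a-c-d\,.
\end{equation}
If $x\ne 1$, Lemma~\ref{corner} gives $|P_{ij}(x)|\ge\frac7{10}h(x)$. If $x=1$,
the four values are $0,1,-1,0$. Hence $P_{ij}(x)=0$ if $i=j$ and $x=1$, and
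$|P_{ij}(x)|\ge\frac7{10}h(x)$ in all other cases.

For $y=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ and
$z=\left(\begin{smallmatrix}a'&b'\\c'&d'\end{smallmatrix}\right)$ we have
\begin{equation}\label{Qij}
\begin{aligned}
Q_{12}&=bb'+bd'+db'\,, &\qquad Q_{11}&=Q_{12}+aa'+ac'+ca'\,,\\
Q_{22}&=Q_{12}+dd'\,, & Q_{21}&=Q_{22}+(a+c)(a'+c')\,.
\end{aligned}
\end{equation}
If $y\neq 1$ and $z\ne 1$, then by Lemma~\ref{corner} each $Q_{ij}$ differs from
$bb'$ by at most $(\frac2{10}+\frac5{100})|bb'|$. If $y\ne 1$ and $z=1$, then
$$ Q_{11}=b+a+c\,,\quad Q_{12}=b\,,\quad Q_{21}=b+a+c+d\,,\quad Q_{22}=b+d$$
differ from $b$ by at most $\frac3{10}|b|$. The case $y=1$, $z\ne 1$ is
symmetric. For $y=z=1$ the four values are $1,0,2,1$. Hence $Q_{12}(1,1)=0$, and
$|Q_{ij}(y,z)|\ge\frac7{10}h(y)h(z)$ in all other cases.

So the product $P_{ij}Q_{ij}$ vanishes for degenerate triples, and has absolute
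value at least $\frac{49}{100}h(w)$ for transversal ones. By (\ref{factor}) only
the case $(i,j)=(2,1)$ remains, in which every triple is transversal. If
$w\neq 1$, then $h(w)\ge 11$ and
$|C_{21}(w)|\ge\frac{49}{100}h(w)-1\ge h(w)/3$. If $w=1$, then
$P_{21}Q_{21}=-2$ and $|C_{21}(w)|\ge 1$. \qed

\subsection{Dynamics of the parabolic generators}

Because the bound in Proposition~\ref{gap} is uniform, one and the same power of
$T_i(1)$ works for all transversal triples. We put
$$ N:=10^5\qquad\mbox{and}\qquad
U_i:=\{u\in\RR^n\;|\ \Vert u-v_i\Vert\le 1/500\}\,,\quad i=1,2\,.$$

\begin{lem}\label{dyn}
Let $(i,w,j)$ be transversal and $u\in U_j$. Then $|f_i(\pi(w)u)|\ge h(w)/6$.
Moreover, for every real $t$ with $|t|\ge N$ there exists $\lambda\in\RR$ such
that
$$ T_i(t)\pi(w)u\in\lambda\,U_i\qquad\mbox{and}\qquad
|\lambda|\ge |t|\,h(w)/6\,.$$
\end{lem}
\prf Proposition~\ref{gap} and (\ref{upper}) give
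$$ |f_i(\pi(w)u)|\ \ge\ |C_{ij}(w)|-9\,\Vert\pi(w)(u-v_j)\Vert\ \ge\
\Big(\frac13-\frac{72}{500}\Big)h(w)\ \ge\ \frac{h(w)}6\,.$$
With $\lambda:=t\,f_i(\pi(w)u)$ we have
$T_i(t)\pi(w)u=\lambda\,(v_i+\lambda^{-1}\pi(w)u)$. Since
$\Vert\pi(w)u\Vert\le 9h(w)$ by (\ref{upper}), the vector $\lambda^{-1}\pi(w)u$
has norm at most $54/N<1/500$. \qed

\subsection{The free groups}\label{free}

Let $E:=A*\langle\tau_1\rangle*\langle\tau_2\rangle$ be the free product of $A$
with two infinite cyclic groups. It is a free group of rank $16$.

\begin{df}\label{groups}
For $g\in F$ and a real number $t\ge N$ we put $k:=(1,1,g)$ and define a
homomorphism $\Phi_{g,t}:E\to G$ by
$$ \Phi_{g,t}|_A=\pi|_A\,,\qquad \Phi_{g,t}(\tau_1)=T_1(N)\,,\qquad
\Phi_{g,t}(\tau_2)=\pi(k)\,T_2(t)\,\pi(k)^{-1}\,.$$
Its image is denoted by $\Gamma(g,t)$.
\end{df}

Only the last of the $16$ generators of $\Gamma(g,t)$ depends on $g$ and $t$.

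\begin{thr}\label{freeconst}
If $g\notin R$, then $\Phi_{g,t}$ is injective and $\Gamma(g,t)$ is discrete.
\end{thr}
\prf We abbreviate $\Phi=\Phi_{g,t}$ and show that every bounded set $\Omega$ of
matrices has finite preimage under $\Phi$. This implies that the image is
discrete and that the kernel is finite, hence trivial because $E$ is torsion
free.

If $\alpha\in A$ and $\pi(\alpha)\in\Omega$, then $h(\alpha)$ is bounded, which
leaves finitely many possibilities for $\alpha$. An element
$\gamma\in E\setminus A$ can be written as
$$ \gamma=\beta_0\,\tau_{i_1}^{m_1}\beta_1\,\tau_{i_2}^{m_2}\cdots
\tau_{i_r}^{m_r}\beta_r$$
with $r\ge 1$, $i_s\in\{1,2\}$, $m_s\in\ZZ\setminus\{0\}$ and $\beta_s\in A$,
where $\beta_s\ne 1$ whenever $1\le s<r$ and $i_s=i_{s+1}$. We choose
$i_0,i_{r+1}\in\{1,2\}$ with $i_0\neq i_1$ and $i_{r+1}\ne i_r$. We further put
$k_1=1$, $k_2=k$, $t_1=N$, $t_2=t$, and
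$$ w_s:=k_{i_s}^{-1}\beta_s\,k_{i_{s+1}}\in F^3\,,\qquad 0\le s\le r\,.$$
The elements $w_s$ and $\beta_s$ have the same first coordinate.

We claim that all triples $(i_s,w_s,i_{s+1})$ are transversal. If
$i_s=i_{s+1}$, then $\beta_s\neq 1$, so its first coordinate is nontrivial by
Lemma~\ref{groupA}~(a). If $(i_s,i_{s+1})=(1,2)$, then $w_s\in A\cdot(1,1,g)$.
Since $g\notin R$, Lemma~\ref{groupA}~(b) shows that the last two coordinates of
$w_s$ are not both trivial. For $(i_s,i_{s+1})=(2,1)$ there is nothing to check.

Now consider the matrix
$$ Y:=\pi(k_{i_0})^{-1}\Phi(\gamma)\,\pi(k_{i_{r+1}})
=\pi(w_0)\,T_{i_1}(m_1t_{i_1})\,\pi(w_1)\cdots
T_{i_r}(m_rt_{i_r})\,\pi(w_r)\,.$$
Starting from $v_{i_{r+1}}\in U_{i_{r+1}}$, we apply the second assertion of
Lemma~\ref{dyn} for $s=r,r-1,\ldots,1$, and then its first assertion for $s=0$.
This yields
$$ |f_{i_0}(Yv_{i_{r+1}})|\ \ge\ \frac{h(w_0)}6\;\prod_{s=1}^r
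\frac{N\,|m_s|\,h(w_s)}6\,.$$
If $\Phi(\gamma)\in\Omega$, the left-hand side is bounded by a constant which
depends only on $\Omega$ and $g$. As $N/6>1$ and $h\ge 1$, this bounds $r$, all
$|m_s|$ and all $h(w_s)$. So the first coordinate of each $\beta_s$ lies in a
fixed finite set, and by Lemma~\ref{groupA}~(a) there are only finitely many
possibilities for $\gamma$. \qed

\section{Undecidable properties of isometry groups}

In this section we complete the description of the groups $\Gamma(g,t)$ and
prove the theorems stated in the introduction.

\subsection{The Zariski closure}

We first show that the Zariski closure does not depend on $g$.

\begin{prp}\label{Zdense}
For all $g\in F$ and $t\ge N$, the group $\Gamma(g,t)$ is Zariski dense in
$\SL_n(\CC)$.
\end{prp}
\prf In this proof all vector spaces are complexified. Let $\overline\Gamma$ be
the Zariski closure and $\gL$ its Lie algebra. The elements $(x,y,z)\in A$ with
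$\psi(x)=1$ form a subgroup of finite index, which by Lemma~\ref{groupA}~(d) is
still Zariski dense in the connected group $\SL_2(\CC)^3$. Therefore
$\overline\Gamma$ contains
$$ H:=\{(x\otimes y\otimes z)\oplus 1\;|\ x,y,z\in\SL_2(\CC)\}\,.$$
Since $\pi(k)\in H$, it also contains $T_1(N)$ and $T_2(t)$, so $v_1\cdot f_1$
and $v_2\cdot f_2$ belong to $\gL$. Conjugation by $(-1)\oplus 1\in H$ separates
the diagonal blocks of a matrix from the others. Hence
$$ (p_1\cdot\varphi_1)\otimes(q_1\cdot\chi_1)\,,\quad e'\cdot f_1\,,\quad
v_2\cdot f'\ \in\ \gL\,.$$

The decomposition $\End(\CC^2)=\CC 1\oplus\sL_2$ splits $\End(V)$ into eight
pairwise nonisomorphic irreducible $H$-modules. It also splits
$\End(\CC^2\otimes\CC^2)$ into four summands which are orthogonal for the trace
form. Let $\eta=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$. The
trace of $(q_1\cdot\chi_1)(y\otimes z)$ is $Q_{11}(y,z)$, and formula
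(\ref{Qij}), which is valid for arbitrary matrices, shows that it equals $1$ for
all $y,z\in\{1,\eta\}$. So $q_1\cdot\chi_1$ has a nonzero component in each of
the four summands. As $p_1\cdot\varphi_1$ is a nonzero element of $\sL_2$, we
conclude that $\gL\supset\sL_2\otimes\End(\CC^4)$. If $\sigma\in\sL_2$ satisfies
$\sigma^2=1$, then $[\sigma\otimes Y,\sigma\otimes Y']=1\otimes[Y,Y']$. Hence
$\gL$ contains $1\otimes\sL_4$ as well, and therefore all of $\sL(V)$. This
settles the case $n=8$.

Let $n>8$. Since $H$ acts irreducibly on $V$, the algebra $\gL$ contains
$e'\cdot f$ and $v\cdot f'$ for all $f\in V^*$ and $v\in V$. Conjugating by the
powers of $\pi(\alpha_1)$, which acts on $V'$ as $\zeta$, we see that $\gL$
contains $\Hom(V,V')$ and $\Hom(V',V)$. These two spaces generate $\sL_n$. \qed

\subsection{Failure of visibility}

Let $\kappa=(x_0,1,1)\in A$ be as in Lemma~\ref{groupA}~(c), and put
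$\mu:=C_{22}(\kappa)$. By Proposition~\ref{gap} this is a nonzero integer, and
it does not depend on $g$. Formulae (\ref{factor}) and (\ref{Pij}) show that
$C_{22}(\kappa^{-1})=-\mu$.

\begin{prp}\label{relation}
If $g\in R$, then $\Gamma(g,t)$ contains a subgroup isomorphic to $\ZZ^2$. If in
addition $t^2\mu^2\notin\ZZ$, then $\Gamma(g,t)$ is dense in $\SL_n(\RR)$.
\end{prp}
\prf We write $\Gamma=\Gamma(g,t)$. By Lemma~\ref{groupA}~(b) there exists
$\alpha\in A$ such that $w:=\alpha k$ has the form $(x,1,1)$. With
$v:=\pi(w)v_2$ and $f:=f_2\circ\pi(w)^{-1}$, the group $\Gamma$ contains
$$ T:=T_1(N)=1+\nu_1\qquad\mbox{and}\qquad
S:=\Phi_{g,t}(\alpha\tau_2\alpha^{-1})=1+\nu_2\,,$$
where $\nu_1=N\,v_1\cdot f_1$ and $\nu_2=t\,v\cdot f$. Proposition~\ref{gap}
gives $f_1(v)=C_{12}(w)=0$ and $f(v_1)=C_{21}(w^{-1})\ne 0$. Consequently
$$ \nu_1^2=\nu_2^2=\nu_1\nu_2=0\qquad\mbox{and}\qquad
\nu_2\nu_1=Nt\,f(v_1)\;v\cdot f_1\neq 0\,.$$
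It follows that $Z:=STS^{-1}T^{-1}=1+\nu_2\nu_1$, and that
$$ T^lZ^m=Z^mT^l=1+l\,\nu_1+m\,\nu_2\nu_1\qquad\forall\,l,m\in\ZZ\,.$$
Left multiplication by $\nu_2$ annihilates $\nu_2\nu_1$ but not $\nu_1$, so
these two nonzero matrices are linearly independent. Hence
$\langle T,Z\rangle\cong\ZZ^2$.

For the second claim we put $\tilde v:=\pi(w\kappa)v_2$ and
$\tilde f:=f_2\circ\pi(w\kappa)^{-1}$. Since $\kappa$ commutes with $k$, we have
$w\kappa=\alpha\kappa k$, and therefore
$$ \tilde S:=1+t\,\tilde v\cdot\tilde f
=\Phi_{g,t}\big(\alpha\kappa\,\tau_2\,(\alpha\kappa)^{-1}\big)\in\Gamma\,.$$
Moreover
$$ f(v)=\tilde f(\tilde v)=0\,,\qquad f(\tilde v)=\mu\,,\qquad
\tilde f(v)=-\mu\,,\qquad f_1(\tilde v)=C_{12}(w\kappa)=0\,.$$
So $v$ and $\tilde v$ span a plane $W\subset\ker f_1$. The maps $S$ and
$\tilde S$ preserve the form $f_1$ and the plane $W$, on which they act in the
basis $v,\tilde v$ by
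$$ \begin{pmatrix}1&t\mu\\0&1\end{pmatrix}\qquad\mbox{and}\qquad
\begin{pmatrix}1&0\\-t\mu&1\end{pmatrix}.$$
The set $D:=\{u\in W\;|\,1+u\cdot f_1\in\Gamma\}$ is an additive subgroup of $W$
which is invariant under $\langle S,\tilde S\rangle$. Because $Z\in\Gamma$, it
contains a nonzero multiple of $v$. Applying $\tilde S$, we see that $D$ spans
$W$. If $\Gamma$ were discrete, $D$ would be a lattice in $W$, and the trace
$2-t^2\mu^2$ of $S\tilde S|_W$ would be an integer.

Hence for $t^2\mu^2\notin\ZZ$ the closure of $\Gamma$ in $\SL_n(\RR)$ has a
nonzero Lie algebra. By Proposition~\ref{Zdense} this is an ideal of the simple
Lie algebra $\sL_n(\RR)$. Since $\SL_n(\RR)$ is connected, $\Gamma$ is dense.
\qed

\subsection{Freeness and discreteness}

We can now put the two cases together.

\begin{thr}\label{Free}
Let $n\ge 8$. From a word $g$ in $s_1,s_2$ one can compute $16$ matrices in
$\SL_n(\ZZ)$, of which only the last depends on $g$, with the following
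properties. They generate a Zariski dense subgroup of $\SL_n$. They are a free
basis of this subgroup if $g\notin R$, and the subgroup contains $\ZZ^2$ if
$g\in R$.

In particular, no algorithm decides whether $16$ given matrices in $\SL_n(\ZZ)$
satisfy a nontrivial relation, whether they generate a free group, or whether
they generate a word hyperbolic group.
\end{thr}
\prf We take the generators of $\Gamma(g,N)$ from Definition~\ref{groups}. They
are integral and computable from $g$. The stated properties are
Proposition~\ref{Zdense}, Theorem~\ref{freeconst} and
Proposition~\ref{relation}. A group which contains $\ZZ^2$ is neither free nor
word hyperbolic, so each of the three algorithms would contradict (\ref{word}).
\qed

At the cost of a larger dimension, the number of generators can be reduced to
two.

\begin{thr}\label{Two}
No algorithm decides whether two given matrices in $\SL_{120}(\ZZ)$ generate a
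free group, or whether they satisfy a nontrivial relation.
\end{thr}
\prf Let $E'$ be a free group of rank two. The kernel of an epimorphism
$E'\to\ZZ/15\ZZ$ is free of rank $16$, and we identify it with $E$. We take
$n=8$ and let $\Psi_g$ be the representation of $E'$ induced from $\Phi_{g,N}$.
The images of the two generators are computable from $g$. They are block
permutation matrices with $15$ blocks in $\SL_8(\ZZ)$, so they belong to
$\SL_{120}(\ZZ)$. The kernel of $\Psi_g$ is the intersection of the conjugates
of $\ker\Phi_{g,N}$ under $15$ coset representatives. In particular, $\Psi_g$ is
injective if $g\notin R$.

Let $g\in R$. Then these conjugates are nontrivial normal subgroups of $E$. Two
such subgroups always intersect nontrivially, for otherwise they would commute
and $E$ would contain $\ZZ^2$. By induction $\ker\Psi_g\ne\{1\}$. Since $E'$ is
Hopfian, $\Psi_g(E')$ is not free of rank two. It is not cyclic either, because
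its subgroup $\Psi_g(E)$ maps onto $\Gamma(g,N)$. Hence $\Psi_g(E')$ is not
free, and the claim follows from (\ref{word}). \qed

\begin{cor}
If two matrices in $\SL_{120}(\ZZ)$ satisfy a nontrivial relation, the length of
the shortest one admits no computable bound in terms of their entries.
\end{cor}
\prf With such a bound, the existence of a relation could be decided by
evaluating finitely many words. \qed

\begin{thr}\label{Discrete}
Let $n\ge 8$. From a word $g$ in $s_1,s_2$ one can compute $16$ matrices in
$\SL_n(\ZZ[1/2])$ which freely generate a discrete and Zariski dense subgroup of
$\SL_n(\RR)$ if $g\notin R$, and which generate a dense subgroup if $g\in R$. In
particular, the discreteness problem in $\SL_n(\RR)$ is undecidable.
\end{thr}
\prf We fix $m\in\NN$ with $2^m>|\mu|$ and put $t:=N+2^{-m}$. Then $t\mu$ is
rational but not an integer, so $t^2\mu^2\notin\ZZ$. By
Theorem~\ref{freeconst} and Propositions~\ref{Zdense} and~\ref{relation}, the
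generators of $\Gamma(g,t)$ have the required properties. \qed

\subsection{Right-angled Artin groups and braid groups}

We close with a version of the construction in which visibility is replaced by
the absence of an edge in a graph. Recall that the {\sf right-angled Artin
group} of a graph is generated by the vertices, subject to the relations that
adjacent vertices commute. Let $F_1$ and $F_2$ be the first two factors of
$F^4$, and
$$ \Lambda:=\big\langle\,F^4,\ \theta_1,\ \theta_2\ \big|\
[\theta_1,F_1]=[\theta_2,F_2]=[\theta_1,\theta_2]=1\,\big\rangle\,.$$
This is a right-angled Artin group with ten generators.

\begin{thr}\label{Artin}
No algorithm decides whether $16$ given elements of $\Lambda$ generate a free
group.
\end{thr}
\prf We embed $F^3$ in $F^4$ by $(x,y,z)\mapsto(x,x,y,z)$, and thereby regard
$A$ and $k=(1,1,g)$ as lying in $F^4$. Let $\Theta_g:E\to\Lambda$ be the
homomorphism which is the inclusion on $A$ and sends $\tau_1$ to $\theta_1$ and
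$\tau_2$ to $k\theta_2k^{-1}$. By (\ref{word}) it suffices to show that
$\Theta_g(E)$ is free if and only if $g\notin R$.

If $g\in R$, there exists $\alpha\in A$ with $\alpha k=(x,x,1,1)$. Then
$\Theta_g(\alpha\tau_2\alpha^{-1})$ is the conjugate of $\theta_2$ by
$(x,1,1,1)$, so it commutes with $\theta_1$. These two elements are independent
in the abelianisation of $\Lambda$, hence they generate $\ZZ^2$.

Now let $g\notin R$. We consider the graph whose vertex set is the disjoint
union of $F^4/F_1$ and $F^4/F_2$, and whose edges are the pairs $\{wF_1,wF_2\}$,
$w\in F^4$. The group $F^4$ acts on this graph and on its right-angled Artin
group $\Delta$. Sending $\theta_i$ to the vertex $F_i$ defines a homomorphism
$\Lambda\to\Delta\rtimes F^4$ which is the identity on $F^4$. Its composition
with $\Theta_g$ maps $\alpha\tau_1\alpha^{-1}$ and $\alpha\tau_2\alpha^{-1}$ to
the vertices
$$ \alpha F_1\qquad\mbox{and}\qquad\alpha kF_2\,,\qquad\alpha\in A\,.$$
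These vertices are pairwise distinct, because $F_1$ and $F_2$ are normal in
$F^4$ and meet $A$ trivially. If $\alpha F_1$ and $\beta kF_2$ were adjacent,
the last two coordinates of $\alpha^{-1}\beta k$ would be trivial, contrary to
Lemma~\ref{groupA}~(b). So no two of them are adjacent. Killing all other
vertices, we see that they freely generate a subgroup of $\Delta$. Finally, $E$
is the semidirect product of the free group on the elements
$\alpha\tau_i\alpha^{-1}$ with $A$. The first factor embeds in $\Delta$ and the
second in $F^4$, so $\Theta_g$ is injective. \qed

\begin{cor}
For all sufficiently large $m$, no algorithm decides whether $16$ given braids
on $m$ strands generate a free group.
\end{cor}
\prf By a theorem of S.~Kim and T.~Koberda (\cite{KK}), every finitely generated
right-angled Artin group embeds in some braid group, hence in all braid groups
on more strands. A fixed embedding of $\Lambda$ is determined by the images of
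ten generators and is therefore computable. \qed

\begin{thebibliography}{HNN}

\bibitem[Bo]{Bo} V.~V.~Borisov, {\sl Simple examples of groups with unsolvable
word problem}, Mat. Zametki {\bf 6} (1969), 521--532.

\bibitem[BK]{BK} E.~Breuillard, G.~Kocharyan, {\sl Undecidability of the
stabilizer and zero-in-the-corner problems for matrix groups}, arXiv preprint.

\bibitem[CHK]{CHK} J.~Cassaigne, T.~Harju, J.~Karhum\"aki, {\sl On the
undecidability of freeness of matrix semigroups}, Internat. J. Algebra Comput.
{\bf 9} (1999), 295--305.

\bibitem[DF]{DF} A.~S.~Detinko, D.~L.~Flannery, {\sl Linear groups and
computation}, Expo. Math. {\bf 37} (2019), 454--484.

\bibitem[GM]{GM} T.~Gelander, C.~Meiri, {\sl Maximal subgroups of
$\SL(n,\ZZ)$}, Transform. Groups {\bf 21} (2016), 1063--1078.

\bibitem[HNN]{HNN} G.~Higman, B.~H.~Neumann, H.~Neumann, {\sl Embedding theorems
for groups}, J. London Math. Soc. {\bf 24} (1949), 247--254.

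\bibitem[Hu]{Hu} S.~P.~Humphries, {\sl Free subgroups of $\SL(n,\ZZ)$, $n>2$,
generated by transvections}, J. Algebra {\bf 116} (1988), 155--162.

\bibitem[K]{K} M.~Kapovich, {\sl Discreteness is undecidable}, Internat. J.
Algebra Comput. {\bf 26} (2016), 467--472.

\bibitem[KDK]{KDK} M.~Kapovich, A.~Detinko, A.~Kontorovich, {\sl List of
problems on discrete subgroups of Lie groups and their computational aspects},
in: Computational aspects of discrete subgroups of Lie groups, Contemp. Math.
{\bf 783}, Amer. Math. Soc., 2023.

\bibitem[KLP]{KLP} M.~Kapovich, B.~Leeb, J.~Porti, {\sl Morse actions of
discrete groups on symmetric spaces}, arXiv:1403.7671.

\bibitem[KK]{KK} S.~Kim, T.~Koberda, {\sl Anti-trees and right-angled Artin
subgroups of braid groups}, Geom. Topol. {\bf 19} (2015), 3289--3306.

\bibitem[KBS]{KBS} D.~A.~Klarner, J.-C.~Birget, W.~Satterfield, {\sl On the
undecidability of the freeness of integer matrix semigroups}, Internat. J.
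Algebra Comput. {\bf 1} (1991), 223--226.

\bibitem[L]{L} G.~Link, {\sl Geometry and dynamics of discrete isometry groups
of higher rank symmetric spaces}, Geom. Dedicata {\bf 122} (2006), 51--75.

\bibitem[Mi]{Mi} K.~A.~Mihailova, {\sl The occurrence problem for direct
products of groups}, Dokl. Akad. Nauk SSSR {\bf 119} (1958), 1103--1105.

\bibitem[M]{M} C.~F.~Miller III, {\sl On group-theoretic decision problems and
their classification}, Ann. of Math. Studies {\bf 68}, Princeton University
Press, 1971.

\bibitem[T]{T} J.~Tits, {\sl Free subgroups in linear groups}, J. Algebra
{\bf 20} (1972), 250--270.

\end{thebibliography}

\end{document}
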